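# The second-order ground state energy of a rotating Bose gas in the Gross–Pitaevskii limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Seiringer proved that the ground state energy of a rotating trapped Bose gas in the Gross–Pitaevskii limit is $Ne_{\rm GP}+o(N)$. We determine it up to $o(1)$. The next term is the minimum of the Bogoliubov energy over all Gross–Pitaevskii minimizers, and ground states condense only into the minimizers that attain it. We assume neither uniqueness nor non-degeneracy of the minimizers, nor smallness of the interaction. The method also answers a question of Nam and Seiringer on degenerate mean-field systems.

## 1. Introduction

Let $\mathfrak h=L^2(\mathbb R^3)$, $D=\nabla+iA$ and $h=D^*D+U$. We assume:

- $A\in C^\infty(\mathbb R^3;\mathbb R^3)$ has bounded curl.
- $U\in C^1$, $U\ge1$, $|\nabla U|\le CU$, and $U(x)\to\infty$ as $|x|\to\infty$.
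- $0\le V\in L^2(\mathbb R^3)$ is radial and compactly supported, with scattering length $\mathfrak a$.

Taking $A=-\frac12\Omega\wedge x$ covers harmonic traps rotating below the critical speed and quartic traps rotating at any speed. On $\mathfrak h^{\otimes_sN}$ consider
$$H_N=\sum_{j=1}^Nh_j+\sum_{i<j}V_N(x_i-x_j),\qquad V_N=N^2V(N\,\cdot),$$
with ground state energy $E_N$. Put $g=8\pi\mathfrak a$ and
$$\mathcal E(u)=\langle u,hu\rangle+\frac g2\int|u|^4,\qquad e_{\rm GP}=\min_{\|u\|=1}\mathcal E(u).$$
Let $\mathcal M$ be the set of minimizers. We write $P_u=|u\rangle\langle u|$, and $\gamma_\Psi$ for the one-particle density matrix of $\Psi$, normalized to trace one.

### Previous results

For $A=0$ the minimizer is unique up to a phase and non-degenerate. In that case $E_N=Ne_{\rm GP}+O(1)$ was proved in [3, 4]. The order-one term was found on the torus by Boccato, Brennecke, Cenatiempo and Schlein [5], and in traps by Brennecke, Schlein and Schraven [6]. The excitation spectrum in traps was obtained by Nam and Triay [7] and in [6].

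Under rotation, vortices can break the axial symmetry [8]. The minimizers then form continuous families, and the Hessian of $\mathcal E$ is degenerate. To my knowledge, the best result in this setting is that of Lieb and Seiringer [1], reproved by Nam, Rougerie and Seiringer [2]. It states that $E_N=Ne_{\rm GP}+o(N)$, and that limits of ground state density matrices are mixtures of the $P_u$ with $u\in\mathcal M$.

Degeneracy is an obstacle even in the mean-field regime. Bogoliubov theory was justified there for one non-degenerate minimizer in [9], and for finitely many in [10]. For degenerate minimizers, Nam and Seiringer [10, end of §2] left open whether $H_N-Ne_{\rm H}$ is bounded below uniformly in $N$. Brooks and Seiringer [11] treated translation-invariant mean-field gases, assuming that symmetry accounts for the whole kernel of the Hessian. They note that their method extends to other symmetries under that assumption.

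### New results

Definition (7) below assigns to each $u\in\mathcal M$ a Bogoliubov energy $e_{\rm B}(u)$. It is the infimum of an explicit quadratic Hamiltonian, and it depends on $V$ only through $\mathfrak a$.

**Theorem 1.** The function $e_{\rm B}$ is finite and lower semicontinuous on the compact set $\mathcal M$. Let $\mathcal M_*$ be the set where it is minimal.

**(a)** As $N\to\infty$,
$$E_N=Ne_{\rm GP}+\min_{u\in\mathcal M}e_{\rm B}(u)+o(1).$$

**(b)** For $u\in\mathcal M$, the number $e_{\rm B}(u)$ is the least value of $\liminf(\langle\Psi_N,H_N\Psi_N\rangle-Ne_{\rm GP})$ over normalized sequences with $\gamma_{\Psi_N}\to P_u$. It is attained as a limit.

**(c)** If $\langle\Psi_N,H_N\Psi_N\rangle=E_N+o(1)$, then the trace-norm distance from $\gamma_{\Psi_N}$ to the convex hull of $\{P_u:u\in\mathcal M_*\}$ tends to zero.

**(d)** If $\{P_u:u\in\mathcal M_*\}$ is infinite, then for each fixed $j$ the $j$-th eigenvalue of $H_N$ is $E_N+o(1)$.

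By (b), $e_{\rm B}$ is constant on symmetry orbits. So (d) applies whenever an element of $\mathcal M_*$ breaks a rotational symmetry of $H_N$.

**Theorem 2.** Let $h\ge1$ be any operator with compact resolvent on $L^2(\mathcal O)$, with $\mathcal O\subset\mathbb R^n$ open. Let $V$ be real and even, with $V(x-y)^2\le C(h_1+h_2)$. Put
$$e_{\rm H}=\inf_{\|u\|=1}\Big(\langle u,hu\rangle+\tfrac12\langle u\otimes u,V\,u\otimes u\rangle\Big).$$
Then on the bosonic space, with $C'$ independent of $N$,
$$\sum_jh_j+\frac1{N-1}\sum_{i<j}V(x_i-x_j)\ge Ne_{\rm H}-C'.$$

Theorem 2 answers the question from [10]. We do not obtain a rate in Theorem 1(a), and we do not treat hard cores or the full excitation spectrum.

### Method

The starting point is the analysis of the rotating Gross–Pitaevskii functional by Feng, Henning and Tang [12, Lemmas 3.3 and 3.4]. They use that its Hessian is a compact perturbation of a coercive operator. Degeneracy is therefore confined to finitely many directions, and the others can be eliminated by a Lyapunov–Schmidt reduction.

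We carry out such a reduction for $H_N$. Finitely many modes are localized by a weak measurement of arbitrarily small energy cost (§4). The remaining modes are eliminated by a penalized minimization (§5). The Morse–Bott condition studied in [12] turns out not to be needed.

Several other ideas are borrowed. The excitation map is from [9]. Completing squares around the scattering solution follows [3] and Brooks [13]. Conditioning on a measurement underlies quantum de Finetti theorems [14]. The correctors of §6 adapt the oscillating test functions of homogenization [15], and they replace the cubic transformations of [5–7]. Finite-dimensional analogues of (a) and (c) are Melin's inequality [16] and Deleporte's quantum selection [17].

## 2. The Bogoliubov energy

Inner products are antilinear in the first slot, and $\langle O\rangle_\Phi=\langle\Phi,O\Phi\rangle$. Throughout, $N$ is large.

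Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h$, with number operator $\mathcal N$. Let $\mathcal F_u\subset\mathcal F$ be the Fock space over $u^\perp$. We write $a\Phi$ for the element $x\mapsto a_x\Phi$ of $\mathfrak h\otimes\mathcal F$, on which one-body operators act in the first factor. For a symmetric kernel $t$, put $t_x=t(x,\cdot)$ and $(t\psi)(x)=\int t(x,y)\overline{\psi(y)}\,dy$.

### One-body estimates

Let $\mathcal Q$ be the form domain of $h$. The operator $h$ has compact resolvent, and $C_c^\infty$ is a core [18]. The diamagnetic inequality gives $\mathcal Q\subset L^6$.

For $\psi\in C_c^\infty$, expanding $\|h\psi\|^2$ and using $|\nabla U|\le CU$ gives $\|D^*D\psi\|\le C\|h\psi\|$. The commutators $[D_i,D_j]$ are bounded, so two integrations by parts give
$$\|D^2\psi\|\le C\|h\psi\|.\tag{1}$$
The diamagnetic and Gagliardo–Nirenberg inequalities now give
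$$\|\psi\|_\infty^2\le C\|h^{1/2}\psi\|\|h\psi\|,\qquad\|D\psi\|_4^2\le C\|h^{1/2}\psi\|^{1/2}\|h\psi\|^{3/2}.\tag{2}$$
These bounds extend to ${\rm Dom}(h)$, whose elements are therefore uniformly continuous. By the Euler–Lagrange equation, $\mathcal M$ is bounded in ${\rm Dom}(h)$ and hence compact in $\mathcal Q$.

Set $C_0=e_{\rm GP}+1$ and $C_1=\sup\{\mathcal E(v):\|v\|=1,\ \langle v,hv\rangle\le2C_0\}$. Call $u$ *admissible* if $u\in{\rm Dom}(h)$, $\|u\|=1$ and $\mathcal E(u)\le C_1$. Minimizers are admissible.

### The scattering solution

Let $f=1-\omega$ solve $-2\Delta f+Vf=0$ with $f\to1$ at infinity. Then $0\le f\le1$ and $\int Vf=g$ (see [3, §2]). By Newton's theorem, $\omega\le\mathfrak a/|x|$ and $|\nabla\omega|\le\mathfrak a/|x|^2$, with equality for large $|x|$.

Fix a radial $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $f_N=f(N\cdot)$ and
$$\varphi_N=N\omega(N\cdot)\chi,\qquad\varphi_\infty=\frac{\mathfrak a\chi}{|x|},\qquad g_N=NV_Nf_N,\qquad g_\infty=g\delta_0.$$
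We choose the support of $\chi$ so small that $\|\varphi_\infty\|_2\|u\|_4^2\le1/8$ for all admissible $u$.

For $N\le\infty$ we have $-2\Delta\varphi_N=g_N-w$, where $w\in C_c^\infty$ does not depend on $N$. By dominated convergence, $\varphi_N$ and $|x|\nabla\varphi_N$ converge in $L^2$, and $\nabla\varphi_N$ converges in $L^1\cap L^{6/5}$.

### Kernels

Let $u$ be admissible, $\rho=|u|^2$ and $Q=1-P_u$. For $N\le\infty$ define
$$k=\varphi_N(x-y)u(x)u(y),\qquad\eta=(Q\otimes Q)k=k-u\otimes m-m\otimes u,$$
where $m=(\varphi_N*\rho-\frac12\langle\rho,\varphi_N*\rho\rangle)u$. With $w$ and $\varphi_N$ evaluated at $x-y$, put
$$r=-w\,u\otimes u+\varphi_N\,(h_1+h_2)(u\otimes u)-2\nabla\varphi_N\cdot(Du\otimes u-u\otimes Du)-(h_1+h_2)(k-\eta).$$
Define also
$$\psi_N=(g_N*\rho)u,\qquad\alpha_N=\langle u,\psi_N\rangle,\qquad\sigma={\rm Re}\langle m,\psi_N\rangle-\tfrac12{\rm Re}\langle\eta,r\rangle,$$
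and let $S$ be the operator with $\langle\psi,S\psi\rangle=\|h^{1/2}\eta\psi\|^2$. We add a subscript $N$ when needed. For finite $N$, the product rule gives
$$(h_1+h_2)\eta=g_N\,u\otimes u+r,\qquad\langle\eta,h_1\eta\rangle=\tfrac12\iint g_N\varphi_N\,\rho\otimes\rho-\sigma.\tag{3}$$

**Lemma 3.** Let $u$ be admissible and $M=\|hu\|$. Uniformly in $u$ and $N\le\infty$,
$$\|\eta\|_2\le\tfrac18,\qquad|m|\le C|u|,\qquad\sup_x\|\eta_x\|\le CM,\qquad\|r\|_2+\|S\|+|\sigma|\le CM^{3/2}.\tag{4}$$
If $u_N\to u$ in ${\rm Dom}(h)$, then the quantities $\eta,r,S,\sigma$ built from $(u_N,N)$ converge to those built from $(u,\infty)$. The convergence is in $L^2$ for $\eta$ and $r$, and in operator norm for $S$.

*Proof.* We have $\|\eta\|_2\le\|k\|_2\le\|\varphi_\infty\|_2\|u\|_4^2$. By (2), $\|u\|_\infty^2\le CM$. The function $F=\varphi_N*\rho$ satisfies $\|F\|_\infty\le C$ and $\|\nabla F\|_\infty+\|\Delta F\|_\infty\le CM$. Hence $|m|\le C|u|$, $\|hm\|\le CM$ and $\|\eta_x\|\le CM$.

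Next, $k\psi=uF$ with $F=\varphi_N*(u\bar\psi)$. Young's inequality gives
$$\|F\|_\infty\le CM^{1/2}\|\psi\|,\qquad\|\nabla F\|_2\le\|\nabla\varphi_N\|_{6/5}\|u\|_6\|\psi\|.$$
Thus $\|S\|\le CM$.

In $r$, only the gradient term needs an argument. Let $\tau_z\psi(x)=e^{i\int_0^1z\cdot A(x+sz)ds}\psi(x+z)$, so that $\|\tau_z\psi-\psi\|_p\le|z|\|D\psi\|_p$. For $y=x+z$,
$$|Du(x)u(y)-u(x)Du(y)|\le\big(|Du||\tau_zu-u|+|u||\tau_zDu-Du|\big)(x).$$
The $L^2(dx)$ norm of the right side is at most $|z|(\|Du\|_4^2+\|u\|_\infty\|D^2u\|)\le C|z|M^{3/2}$. Since $|z|\nabla\varphi_N$ is bounded in $L^2$, (4) follows.

All terms of $\eta$, $r$ and $h^{1/2}\eta$ are bounded polynomials in $u\in{\rm Dom}(h)$. They were estimated using norms in which $\varphi_N$ converges, except for the terms containing $g_N*\rho$. For those, use $g_N*|u_N|^2\to g|u|^2$ in $L^2$. ∎

### The quadratic Hamiltonian

Let $u\in\mathcal M$ and $\mu=\langle u,hu\rangle+\alpha_\infty$. For $\Phi\in{\rm Dom}(\mathcal N^{1/2})$ put
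$$X_\infty(x)=a_x\Phi+a^*(\eta_{\infty,x})\Phi,\qquad\xi_\Phi(x)=2u(x)a_x\Phi,$$
$$\langle R_\infty\rangle_\Phi=\Big\langle\sigma_\infty-\frac{\alpha_\infty}2-d\Gamma(\mu+S_\infty)\Big\rangle_\Phi-{\rm Re}\iint r_\infty(x,y)\langle a_xa_y\Phi,\Phi\rangle.\tag{5}$$
On the domain $\mathcal D_u=\{\Phi\in\mathcal F_u\cap{\rm Dom}(\mathcal N^{1/2}):X_\infty\in\mathcal Q\otimes\mathcal F\}$ define
$$q_u(\Phi)=\|h^{1/2}X_\infty\|^2+\frac g2\|\xi_\Phi\|^2+\langle R_\infty\rangle_\Phi,\tag{6}$$
$$e_{\rm B}(u)=\inf\{q_u(\Phi):\Phi\in\mathcal D_u,\ \|\Phi\|=1\}.\tag{7}$$
Conjugation by $e^{is\mathcal N}$ shows that $e_{\rm B}(u)$ does not depend on the phase of $u$. Theorem 1(b) will show that it does not depend on $\chi$.

For orientation only, a formal expansion of (6) gives the usual Bogoliubov Hamiltonian
$$d\Gamma(h+2g\rho-\mu)+\frac g2\int(u^2a_x^*a_x^*+{\rm h.c.})-\frac g2\int\rho^2,$$
plus its divergent counterterm.

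## 3. An exact identity

Fix an admissible $u$. The excitation map [9] identifies an $N$-particle vector $\Psi$ unitarily with a vector $\Phi=(\Phi_n)_{n\le N}\in\mathcal F_u$, through
$$\Psi=\sum_n\frac{a^*(u)^{N-n}}{\sqrt{(N-n)!}}\Phi_n.$$
Put $\theta=\theta(\mathcal N)=(1-\mathcal N/N)_+^{1/2}$ and $\beta=\theta(\mathcal N)\theta(\mathcal N+1)$. Under the same identification for $N-1$ and $N-2$ particles,
$$a_x\Psi\cong a_x\Phi+\sqrt Nu(x)\theta\Phi,\qquad a_xa_y\Psi\cong a_xa_y\Phi+\sqrt NJ+Nu(x)u(y)\beta\Phi,\tag{8}$$
where $J(x,y)=(u(x)a_y+u(y)a_x)\theta\Phi$. Define
$$X(x)=a_x\Phi+a^*(\eta_x)\beta\Phi,\qquad Y(x,y)=a_xa_y\Phi+\sqrt NJ(x,y)+k(x,y)\beta\Phi,$$
$$\mathcal K=\|(X,Y)\|_N^2:=\|h^{1/2}X\|^2+\frac12\iint V_N(x-y)\|Y(x,y)\|^2.$$

**Lemma 4.** For normalized $\Psi$ of finite energy,
$$\langle H_N\rangle_\Psi=N\mathcal E(u)+\ell+\mathcal K+\langle R_N\rangle_\Phi,\qquad\ell=2N\,{\rm Re}\langle u,\gamma_\Psi Q(h+g\rho)u\rangle.\tag{9}$$
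Here $R_N$ is a quadratic form on $\mathcal F$ with $\pm R_N\le CM^{3/2}(\mathcal N+1)$. If $u_N\to u\in\mathcal M$ in ${\rm Dom}(h)$, then $(\mathcal N+1)^{-1/2}(R_N-R_\infty)(\mathcal N+1)^{-1/2}\to0$ strongly.

*Proof.* By (8),
$$\langle d\Gamma(h)\rangle_\Psi=\|h^{1/2}a\Phi\|^2+2\sqrt N\,{\rm Re}\langle a(hu)\Phi,\theta\Phi\rangle+\langle u,hu\rangle\langle N-\mathcal N\rangle_\Phi.$$
Put
$$\mathsf A={\rm Re}\iint g_N\,u(x)u(y)\langle a_xa_y\Phi,\beta\Phi\rangle+\frac12\|\beta\Phi\|^2\iint g_N\varphi_N\,\rho\otimes\rho.$$
The commutation relations and (3) give
$$\|h^{1/2}X\|^2=\|h^{1/2}a\Phi\|^2+\mathsf A+{\rm Re}\iint r\langle a_xa_y\Phi,\beta\Phi\rangle-\langle\sigma-d\Gamma(S)\rangle_{\beta\Phi}.$$
On the support of $V_N$ we have $Nf_N=N-\varphi_N$, so $a_xa_y\Psi\cong Y+Nf_Nu(x)u(y)\beta\Phi$ there. The interaction energy $\frac12\iint V_N\|a_xa_y\Psi\|^2$ therefore equals
$$\frac12\iint V_N\|Y\|^2+\mathsf A+2\sqrt N\,{\rm Re}\langle a(\psi_N)\theta\Phi,\beta\Phi\rangle+\frac N2\alpha_N\|\beta\Phi\|^2.$$
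Moreover, for every $\psi\in\mathfrak h$,
$$\langle a(\psi)\theta\Phi,\beta\Phi\rangle=\Big\langle a(\psi)\Phi,\Big(1-\frac{\mathcal N+1}N\Big)\theta\Phi\Big\rangle,\qquad\langle a(\psi)\Phi,\theta\Phi\rangle=\sqrt N\langle u,\gamma_\Psi Q\psi\rangle.\tag{10}$$
When we add the two energies, $\mathsf A$ cancels. We obtain (9) with
$$\begin{aligned}\langle R_N\rangle_\Phi={}&-\langle u,hu\rangle\langle\mathcal N\rangle_\Phi+\tfrac N2\big(\alpha_N\|\beta\Phi\|^2-\alpha_\infty\|\Phi\|^2\big)\\&+2\sqrt N\,{\rm Re}\langle a(\psi_N-\psi_\infty)\Phi,\theta\Phi\rangle-\tfrac2{\sqrt N}{\rm Re}\langle a(\psi_N)\Phi,(\mathcal N+1)\theta\Phi\rangle\\&-{\rm Re}\iint r\langle a_xa_y\Phi,\beta\Phi\rangle+\langle\sigma-d\Gamma(S)\rangle_{\beta\Phi}.\end{aligned}$$

The function $g_N$ has range $O(1/N)$, and $\|\nabla\rho\|^2\le CM$. Hence $\|\psi_N-\psi_\infty\|\le CM/N$ and
$$|\alpha_N-\alpha_\infty|=\tfrac12\iint g_N(x-y)(\rho(x)-\rho(y))^2\le CM/N^2.$$
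Also $0\le N(1-\beta^2)\le2\mathcal N+1$ and $(\mathcal N+1)\theta^2\le N$. Together with (4), this proves the bound on $R_N$.

On each particle-number sector, $\theta,\beta\to1$ and $N(1-\beta^2)\to2\mathcal N+1$. Lemma 3 thus gives convergence to (5) on vectors with finitely many particles. The uniform bound extends it to strong convergence. ∎

## 4. Localizing finitely many modes

Let $\Pi=\mathbf 1(h\le\Lambda)$ have rank $d$, and put $\Pi^\perp=1-\Pi$. Let $B_1,\dots,B_{d^2}$ be a Hilbert–Schmidt orthonormal basis of the Hermitian operators on ${\rm Ran}\,\Pi$, extended by zero. On the $N$-particle space define
$$O_j=N^{-1/2}d\Gamma(B_j),\qquad Z_b=\sum_j(O_j-b_j)^2,\qquad s(\Psi)=\min_{b\in\mathbb R^{d^2}}\|Z_b\Psi\|.$$
In this section constants may depend on $\Lambda$.

**Lemma 5.** Let $\Psi$ be normalized with finite energy, and let $0<\varepsilon\le1$. There is a random normalized vector $\Psi_b$ such that
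$$\mathbb E\langle H_N\rangle_{\Psi_b}\le\Big(1+\frac{C\varepsilon}N\Big)\langle H_N\rangle_\Psi,\qquad\mathbb E\,s(\Psi_b)\le\frac C\varepsilon,\qquad\|\mathbb E\gamma_{\Psi_b}-\gamma_\Psi\|_1\le\frac C{\sqrt N}.$$

*Proof.* Put $F_j(b_j)=(\varepsilon/\pi)^{1/4}e^{-\varepsilon(O_j-b_j)^2/2}$ and $\widetilde\Psi_b=F_{d^2}(b_{d^2})\cdots F_1(b_1)\Psi$. Give $b$ the probability law $\|\widetilde\Psi_b\|^2db$, and let $\Psi_b=\widetilde\Psi_b/\|\widetilde\Psi_b\|$.

Each $O_j$ has finite spectrum and preserves the form domain of $H_N$. For any density matrix $\Gamma$, Gaussian integration gives
$$\int F_j(b_j)\Gamma F_j(b_j)\,db_j=\mathbb E_{t_j}\,e^{it_jO_j}\Gamma e^{-it_jO_j},\tag{11}$$
where $t_j$ is a centred Gaussian of variance $\varepsilon/2$. Here $e^{itO_j}=(e^{i\tau B_j})^{\otimes N}$ with $\tau=t/\sqrt N$. The third estimate follows at once.

*Energy.* Let $L_\tau=e^{i\tau B_j}\otimes e^{i\tau B_j}-1$. Its range lies in that of $1-\Pi^\perp\otimes\Pi^\perp$. On this subspace $\|V_N^{1/2}\psi\|\le CN^{-1/2}\|\psi\|$, because ${\rm Ran}\,\Pi\subset L^\infty$ and $\|V_N\|_1\le C/N$. Since $\|L_\tau\|\le C|\tau|$ and $\|L_\tau+L_{-\tau}\|\le C\tau^2$, we get
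$$\frac12\sum_\pm\|V_N^{1/2}(1+L_{\pm\tau})\psi\|^2\le(1+C\tau^2)\|V_N^{1/2}\psi\|^2+\frac{C\tau^2}N\|\psi\|^2.$$
Since $\Pi$ commutes with $h$, we also have $\frac12\sum_\pm e^{\mp i\tau B_j}he^{\pm i\tau B_j}\le h+C\tau^2$. Sum over pairs and particles, and use $H_N\ge N$. Each operation (11) then multiplies the energy by at most $1+C\varepsilon/N$.

*Spread.* Fix $j$ and consider $\int\|(O_j-b_j)^2\widetilde\Psi_b\|^2db$. By (11), integrating over the $b_l$ with $l>j$ replaces the corresponding factors by a random unitary $\mathcal U$. We have
$$\mathcal U^*O_j\mathcal U=O_j+\Delta,\qquad\Delta=N^{-1/2}d\Gamma(B'),\qquad\|B'\|\le2N^{-1/2}\sum_l|t_l|.$$
Thus $\|\Delta\|+\|[O_j,\Delta]\|\le C\sum_l|t_l|$, and
$$\|(O_j-b_j)^2\mathcal U\psi\|\le C\Big(1+\sum_l|t_l|\Big)^2\big\|(1+(O_j-b_j)^2)\psi\big\|.$$
Finally, $\int F_j(b_j)^2(1+(O_j-b_j)^2)^2db_j$ is a scalar bounded by $C\varepsilon^{-2}$. Hence $\mathbb E\|Z_b\Psi_b\|^2\le C\varepsilon^{-2}$. ∎

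For a unit vector $u$, write $n_u=N(1-\langle u,\gamma_\Psi u\rangle)$. This equals $\langle\mathcal N\rangle_\Phi$, where $\Phi$ is the excitation vector relative to $u$.

**Lemma 6.** Suppose ${\rm Tr}\,h\gamma_\Psi\le C_0$, $\Lambda\ge8C_0$ and $s(\Psi)\le K$. Let $N$ be large depending on $K$ and $\Lambda$.

(i) There is a unit vector $p\in{\rm Ran}\,\Pi$ with $\|d\Gamma(\Pi-P_p)\Psi\|\le CK$ and $\langle p,\gamma_\Psi p\rangle\ge3/4$.

(ii) Let $v$ be a unit eigenvector for the largest eigenvalue $\lambda$ of $\gamma_\Psi$. Then $\lambda\ge3/4$ and $\langle v,hv\rangle\le2C_0$. If $u$ is a unit vector with $\|\Pi^\perp u\|^2\le1/8$ and $\Phi$ is the excitation vector relative to $u$, then
$$n_v\le CK+8\|\Pi^\perp a\Phi\|^2.\tag{12}$$

*Proof.* (i) Choose $b$ attaining $s(\Psi)$. Let $\sqrt N\sum_jb_jB_j$ have eigenvalues $c_1\ge\dots\ge c_d$ and eigenvectors $p_i\in{\rm Ran}\,\Pi$. Put $\mathsf n_i=d\Gamma(P_{p_i})$. The sum $\sum_jd\Gamma(B_j)^2$ does not depend on the basis. Evaluating it with the matrix units of the $p_i$ gives
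$$NZ_b=\sum_i(\mathsf n_i-c_i)^2+\sum_{i\ne l}\mathsf n_i(\mathsf n_l+1).$$
Take $p=p_1$ and $L=\sum_{i\ge2}\mathsf n_i$. All these operators commute.

If $c_1\ge N/(4d)$, distinguishing $\mathsf n_1\ge c_1/2$ from $\mathsf n_1<c_1/2$ gives
$$L\le\frac{2\mathsf n_1L}{c_1}+\frac{4N(\mathsf n_1-c_1)^2}{c_1^2}\le CZ_b.$$
If $c_1<N/(4d)$, then ${\rm Tr}\,\Pi^\perp\gamma_\Psi\le1/8$ gives $N/4\le\sum_i\langle\mathsf n_i-c_i\rangle_\Psi\le(dNK)^{1/2}$. This is false for large $N$.

So $\|L\Psi\|\le CK$, and $1-\langle p,\gamma_\Psi p\rangle\le1/8+CK/N\le1/4$.

(ii) The first two claims follow from (i). Also $\lambda(1-|\langle p,v\rangle|^2)\le1/4$, so $|\langle p,v\rangle|^2\ge1/2$. Hence for $\psi\perp v$,
$$\|\psi\|^2\le2\|(\Pi-P_p)\psi\|^2+2\|\Pi^\perp\psi\|^2.\tag{13}$$
Inserting $\|\Pi^\perp\psi\|^2\le2\|\Pi^\perp Q\psi\|^2+\frac14\|\psi\|^2$ gives
$$\|\psi\|^2\le4\|(\Pi-P_p)\psi\|^2+8\|\Pi^\perp Q\psi\|^2.$$
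Take the trace against $N(\gamma_\Psi-\lambda P_v)$, which is supported on $v^\perp$ and lies between $0$ and $N\gamma_\Psi$. This gives (12). ∎

## 5. Eliminating the remaining modes

**Proposition 7.** There is a constant $\kappa$ such that the following holds with $\Lambda=32\kappa$. Suppose $\langle H_N\rangle_\Psi\le C_0N$, $s(\Psi)\le K$ and $N\ge N_0(K)$. Then there is an admissible $u$ for which
$$\|hu\|\le C\sqrt\kappa,\qquad\|Q(h+g\rho)u\|^2\le\frac{2\kappa^2n_u}N,\qquad\ell\ge0,\qquad\pm R_N\le\frac\kappa2(\mathcal N+1),\tag{14}$$
and
$$\langle H_N\rangle_\Psi\ge N\mathcal E(u)+\tfrac12\mathcal K+n_u-C_K.\tag{15}$$

*Proof.* Let $\kappa\ge\max(4,C_0,2C_1)$, and take $v,\lambda$ from Lemma 6. Let $u$ minimize
$$\mathcal E(u)+\kappa\big(1-|\langle v,u\rangle|^2\big)$$
on the unit sphere. A minimizer exists by compactness. Comparison with $v$ gives $\mathcal E(u)+\kappa\|Qv\|^2\le C_1$, so $|\langle u,v\rangle|^2\ge1/2$.

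The Euler–Lagrange equation shows that $u\in{\rm Dom}(h)$ and
$$Q(h+g\rho)u=\kappa\langle v,u\rangle Qv.$$
Thus $\|hu\|\le C\sqrt\kappa$, with $C$ independent of $\kappa$. Lemma 4 gives $\pm R_N\le C_2\kappa^{3/4}(\mathcal N+1)$, with $C_2$ also independent of $\kappa$. We now fix $\kappa$ so large that $C_2\kappa^{3/4}\le\kappa/2$.

The second bound in (14) follows from $n_u\ge N\lambda\|Qv\|^2$. Since $\gamma_\Psi v=\lambda v$, the linear term is
$$\ell=2\kappa|\langle u,v\rangle|^2(n_u-n_v)\ge\kappa(n_u-n_v)\ge0.$$

The definition of $X$ gives $\|\Pi^\perp a\Phi\|^2\le2\mathcal K/\Lambda+2\|\eta\|_2^2(n_u+1)$. Also $\|\Pi^\perp u\|^2\le C_1/\Lambda\le1/8$. So (12) and (4) give
$$\kappa n_v\le C_K+\tfrac12\mathcal K+\tfrac\kappa4(n_u+1).$$
Inserting these bounds in (9) yields $\langle H_N\rangle_\Psi\ge N\mathcal E(u)+\frac12\mathcal K+\frac\kappa4n_u-C_K$. ∎

The constants $\kappa$ and $\Lambda$ stay fixed through §8.

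## 6. The lower bound

A *test field* is a finite sum $\xi(x)=\sum_j\zeta_j(x)\Xi_j$ with $\zeta_j\in C_c^\infty$ and $\Xi_j\in{\rm Dom}(\mathcal N^{1/2})$. Test fields are dense in $\mathfrak h\otimes\mathcal F$. Write $\hat\xi(x,y)=\xi(\frac{x+y}2)$, and define the corrector $W_N$ by
$$t_j(x,y)=\frac{\varphi_N(x-y)}{\sqrt N}\zeta_j\Big(\frac{x+y}2\Big),\qquad T_N(x)=-\sum_ja^*(t_{j,x})\Xi_j,\qquad W_N=(T_N,\sqrt Nf_N\hat\xi).$$

**Lemma 8.** The sequence $T_N$ is bounded in $\mathcal Q\otimes\mathcal F$ and tends to zero in $\mathfrak h\otimes\mathcal F$.

Let admissible $u_N$ converge to $u\in\mathcal M$ in ${\rm Dom}(h)$. Let $\Phi_N$ be excitation vectors relative to $u_N$, with associated $X_N,Y_N,\mathcal K_N$. Suppose $\Phi_N\rightharpoonup\Phi$ in ${\rm Dom}(\mathcal N^{1/2})$ and $\|h^{1/2}X_N\|\le C$. Then $\Phi\in\mathcal D_u$, and for every test field $\xi$,
$$\mathcal K_N=\|(X_N-X_\infty,Y_N)-W_N\|_N^2+\|h^{1/2}X_\infty\|^2+\frac g2\big(\|\xi_\Phi\|^2-\|\xi-\xi_\Phi\|^2\big)+o(1).\tag{16}$$

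*Proof. The norm of $W_N$.* The kernels $t_j$ are supported in a fixed compact set. Direct estimates and Young's inequality give
$$\|t_j\|_2+\sup_x\|t_{j,x}\|+\sup_{\|\psi\|=1}\|h^{1/2}t_j\psi\|\le CN^{-1/2}.\tag{17}$$
Also $\|h_1^{1/2}t_j\|_2\le C$, because $\|\nabla\varphi_N\|_2^2\le CN$. This proves the claims about $T_N$. In particular $T_N\rightharpoonup0$ in $\mathcal Q\otimes\mathcal F$.

The scattering equation gives
$$h_1t_j=\frac{g_N(x-y)}{2\sqrt N}\zeta_j\Big(\frac{x+y}2\Big)+t_j'.\tag{18}$$
Here $t_j'$ has fixed compact support and $|t_j'|\le CN^{-1/2}(1+\varphi_N+|\nabla\varphi_N|)(x-y)$. Since $L^{6/5}\subset\mathcal Q^*$, we have $\|h_1^{-1/2}t_j'\|_2\le CN^{-1/2}$. It follows that
$$\langle t_i,h_1t_j\rangle\to\tfrac12\langle\zeta_i,\zeta_j\rangle\int Vf\omega.$$
By the commutation relations, $\|h^{1/2}T_N\|^2$ equals $\sum_{i,j}\langle t_i,h_1t_j\rangle\langle\Xi_i,\Xi_j\rangle$ plus a normal-ordered term. That term is $O(1/N)$ by the last bound in (17). Therefore
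$$\|W_N\|_N^2\to\frac12\|\xi\|^2\int(Vf\omega+Vf^2)=\frac g2\|\xi\|^2.\tag{19}$$

*The cross term.* From the definitions,
$$Y_N=a_yX_N(x)+\sqrt NJ+I,\qquad I=(k-\eta)(x,y)\beta\Phi_N-a^*(\eta_x)a_y\beta\Phi_N.\tag{20}$$
By (18),
$$\langle h^{1/2}T_N,h^{1/2}X_N\rangle=-\frac1{2\sqrt N}\iint g_N\langle\hat\xi,a_yX_N(x)\rangle+O(N^{-1/2}).$$
The second components of $W_N$ and $(X_N,Y_N)$ pair to $\frac1{2\sqrt N}\iint g_N\langle\hat\xi,Y_N\rangle$. So the terms containing $a_yX_N(x)$ cancel.

By (4), $\|(\mathcal N+1)^{-1/2}I\|\le C(|u_N(y)|+\|a_y\Phi_N\|)$. Hence $I$ contributes $O(N^{-1/2})$. By symmetry, $J$ contributes
$$\iint g_N(x-y)u_N(x)\langle\hat\xi(x,y),a_y\theta\Phi_N\rangle.$$
Now $u_N\to u$ uniformly, $g_N$ is an approximate identity of mass $g$, and $a\theta\Phi_N\rightharpoonup a\Phi$. Thus
$$\langle W_N,(X_N,Y_N)\rangle_N\to\frac g2\langle\xi,\xi_\Phi\rangle.\tag{21}$$

*Conclusion.* Lemma 3 gives $X_N\rightharpoonup X_\infty$ in $\mathfrak h\otimes\mathcal F$, and hence in $\mathcal Q\otimes\mathcal F$. Also $a(u_N)\Phi_N=0$ implies $a(u)\Phi=0$. So $\Phi\in\mathcal D_u$.

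Apply $\|F\|^2=\|F-F'\|^2+2{\rm Re}\langle F',F\rangle-\|F'\|^2$ with $F=(X_N,Y_N)$ and $F'=(X_\infty,0)+W_N$. The two weak limits, (19) and (21) give (16). ∎

**Proposition 9.** Suppose that $\langle H_N\rangle_{\Psi_N}\le Ne_{\rm GP}+K$ and $s(\Psi_N)\le K$ along a sequence $N\to\infty$. Then there is $u\in\mathcal M$ such that, along a subsequence, $\gamma_{\Psi_N}\to P_u$ and
$$\liminf\big(\langle H_N\rangle_{\Psi_N}-Ne_{\rm GP}\big)\ge e_{\rm B}(u).$$

*Proof.* We pass to subsequences freely. Take $u_N$ from Proposition 7. By (15),
$$N(\mathcal E(u_N)-e_{\rm GP})+\mathcal K_N+\langle\mathcal N\rangle_{\Phi_N}\le C.$$

*Step 1: compactness.* The $u_N$ are bounded in ${\rm Dom}(h)$, so they converge in $\mathcal Q$ to some $u\in\mathcal M$. By the second bound in (14), they converge in ${\rm Dom}(h)$. Clearly $\gamma_{\Psi_N}\to P_u$.

Let $\Phi_N\rightharpoonup\Phi$ in ${\rm Dom}(\mathcal N^{1/2})$. For $\Lambda'>0$,
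$$\|\mathbf 1(h>\Lambda')a\Phi_N\|\le(\mathcal K_N/\Lambda')^{1/2}+C\|\mathbf 1(h_1>\Lambda')\eta_N\|_2.$$
Since $\eta_N$ converges in $L^2$, the right side tends to zero as $\Lambda'\to\infty$, uniformly in $N$. So the $\Phi_N$ are uniformly close to a finite-dimensional space of vectors with boundedly many particles in finitely many modes. Hence $\Phi_N\to\Phi$ in norm, and $\|\Phi\|=1$.

Put $\Phi_N'=\Phi_N-\Phi$ and $\nu=\lim\|a\Phi_N'\|^2$. The defect $\nu$ may be positive. Lemma 4 and (14) give
$$\liminf\langle R_N\rangle_{\Phi_N}\ge\langle R_\infty\rangle_\Phi-\kappa\nu/2.\tag{22}$$

*Step 2: the defect is controlled by high modes.* Take $p_N\to p$ from Lemma 6(i). Then $|\langle p,u\rangle|^2\ge3/4$. Put $\Pi_N'=\Pi-P_{p_N}$ and $\Pi'=\Pi-P_p$.

For unit vectors $\psi\in{\rm Ran}\,\Pi_N'$, Lemma 6(i) bounds $\|a(\psi)\Psi_N\|$ and $\|a(\psi)^2\Psi_N\|$ uniformly. The first formula in (8) then gives $\sqrt N|\langle\psi,u_N\rangle|\le C$. The second gives $\|a(\psi)^2\Phi_N\|\le C$.

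Thus $d\Gamma(\Pi_N')\Phi_N$ is bounded, and it converges weakly to $d\Gamma(\Pi')\Phi$. Pairing with $\Phi_N\to\Phi$ gives $\|\Pi_N'a\Phi_N\|\to\|\Pi'a\Phi\|$. Therefore $\Pi'a\Phi_N'\to0$.

We also have $a(u)\Phi_N'=a(u-u_N)\Phi_N\to0$. Inequality (13) holds for all $\psi\perp u$, so
$$\nu\le2\liminf\|\Pi^\perp a\Phi_N'\|^2.$$
In $\mathfrak h\otimes\mathcal F$ we have $X_N-X_\infty=a\Phi_N'+a^*(\eta_{N,\cdot})\beta\Phi_N'+o(1)$. Since $\|\eta_N\|_2\le1/8$, this gives
$$\nu\le4\liminf\|\Pi^\perp(X_N-X_\infty)\|^2+\nu/16.$$

*Step 3: conclusion.* Since $T_N\to0$ in $\mathfrak h\otimes\mathcal F$, the first term of (16) is at least $\Lambda\nu/5-o(1)$. This compensates the loss in (22), because $\Lambda=32\kappa$. Using $\mathcal E(u_N)\ge e_{\rm GP}$ and $\ell\ge0$ in (9), we get
$$\liminf\big(\langle H_N\rangle_{\Psi_N}-Ne_{\rm GP}\big)\ge q_u(\Phi)-\frac g2\|\xi-\xi_\Phi\|^2.$$
Let $\xi\to\xi_\Phi$. ∎

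## 7. The upper bound

**Proposition 10.** For $u\in\mathcal M$ and real $E>e_{\rm B}(u)$, there are normalized $\Psi_N$ with $\gamma_{\Psi_N}\to P_u$ and $\limsup(\langle H_N\rangle_{\Psi_N}-Ne_{\rm GP})\le E$.

*Proof.* For $N\le\infty$ put
$$\mathbb A(t)=\frac12\iint t(x,y)a_x^*a_y^*,\qquad G_N=e^{-\mathbb A(\eta_N)}.$$
If $\Theta$ has at most $n$ particles, then $\|\mathbb A(t)^j\Theta\|/j!\le C_n(j+1)^n\|t\|_2^j\|\Theta\|$. So $G_N$ is defined by its series on such vectors. For fixed $n$, it converges to $G_\infty$ in norm as a map into ${\rm Dom}(\mathcal N^l)$, for every $l$. It commutes with creation operators, and
$$(a_x+a^*(\eta_{N,x}))G_N=G_Na_x.\tag{23}$$
Let $\mathcal P$ be the span of the vectors $a^*(v_1)\cdots a^*(v_n)|0\rangle$ with $n\ge0$ and $v_i\in\mathcal Q\cap u^\perp$.

*Step 1: $G_\infty\mathcal P$ is a core.* We show that it is dense in $\mathcal D_u$ for the norm $\|h^{1/2}X_\infty\|+\|(\mathcal N+1)^{1/2}\Phi\|$, in which $q_u$ is continuous. It is contained in $\mathcal D_u$ by (23).

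Regard $\eta=\eta_\infty$ as an antilinear Hilbert–Schmidt operator on $u^\perp$, and put $B=(1-\eta^2)^{-1/2}$. The operators $c(\psi)=a(B\psi)+a^*(\eta B\psi)$ define a Bogoliubov transformation. By Shale's theorem [19], there is a unitary $\mathbb T$ on $\mathcal F_u$ with $\mathbb Ta(\psi)\mathbb T^*=c(\psi)$. Both $\mathbb T$ and $\mathbb T^*$ are bounded on ${\rm Dom}(\mathcal N^{1/2})$. By (23), $\mathbb T|0\rangle$ is a multiple of $G_\infty|0\rangle$.

We have $X_\infty=(B^{-1}\otimes\mathbb T)\,a\,\mathbb T^*\Phi$. By (4), $\eta$ maps $\mathfrak h$ boundedly into $\mathcal Q$, so $B^{\pm1}$ are bounded on $\mathcal Q\cap u^\perp$. The norm above is therefore equivalent to $\|(d\Gamma(h)+1)^{1/2}\mathbb T^*\Phi\|$. Hence $\mathbb T\mathcal P$ is dense in $\mathcal D_u$, and also in $\mathcal F_u$. Commuting the operators $c^*(v_i)$ through $G_\infty$ with (23) shows that $\mathbb T\mathcal P\subset G_\infty\mathcal P$.

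*Step 2: the trial state.* Choose a normalized $\Phi=G_\infty\Theta$ with $\Theta\in\mathcal P$ and $q_u(\Phi)<E$. Choose a test field $\xi=\sum_j\zeta_jG_\infty\Theta_j$ with $\Theta_j\in\mathcal P$. By Step 1, $\xi$ can be taken arbitrarily close to $\xi_\Phi$.

Let $\tilde t_j=(Q\otimes Q)t_j$. By (17), $t_j-\tilde t_j=u\otimes m_j+m_j\otimes u$ with $m_j=O(N^{-1/2})$ in $\mathcal Q\cap L^\infty$. Define
$$\Theta^N=\Theta-\sum_j\mathbb A(\tilde t_j)\Theta_j,\qquad z(n)=\prod_{i=0}^{n-1}\theta(i),\qquad\Phi_N=z(\mathcal N)G_N\Theta^N.$$
Then $\Phi_N\in\mathcal F_u$ has at most $N$ particles, and $\Phi_N\to\Phi$ in every ${\rm Dom}(\mathcal N^l)$.

Since $z(n+2)=z(n)\beta(n)$, (23) gives the exact formula
$$X_N(x)=z(\mathcal N+1)G_Na_x\Theta^N.$$
In $\mathcal Q\otimes\mathcal F$ we have $a_x\Theta^N=a_x\Theta-\sum_ja^*(t_{j,x})\Theta_j+O(N^{-1/2})$, and this sequence is bounded. Hence
$$X_N-X_\infty-T_N\to0\quad\text{in }\mathcal Q\otimes\mathcal F.\tag{24}$$

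*Step 3: the potential term.* Write $F\approx F'$ if $\iint V_N\|F-F'\|^2\to0$. Since $\|V_N\|_1\le C/N$, a term is $\approx0$ if its norm is at most $F_N(x)+F_N(y)$ with $F_N$ bounded in $L^2$.

This applies to $I$ in (20). Next,
$$a_yX_N(x)=z(\mathcal N+2)G_N\big(a_y-a^*(\eta_{N,y})\big)a_x\Theta^N.$$
By (4), (17) and $\mathcal Q\subset L^4$, the criterion applies to every term here except the contraction $-\sum_jt_j(x,y)\Theta_j$ in $a_ya_x\Theta^N$. Since $\iint V_N|t_j|^2\le C$, we obtain $a_yX_N(x)\approx-\sqrt N(1-f_N)\hat\xi$. So (20) gives
$$Y_N-\sqrt Nf_N\hat\xi\approx\sqrt N(J-\hat\xi).$$
Now $NV_N$ is an approximate identity of mass $\|V\|_1$, and $a\theta\Phi_N\to a\Phi$ in norm. Uniform continuity of $u$ and continuity of translations in $L^2$ give
$$\iint V_N\|Y_N-\sqrt Nf_N\hat\xi\|^2\to\|V\|_1\|\xi_\Phi-\xi\|^2.\tag{25}$$

Let $\Psi_N$ have excitation vector $\Phi_N/\|\Phi_N\|$. Then $\gamma_{\Psi_N}\to P_u$, and $\ell=0$ because $u\in\mathcal M$. Lemma 4, (16), (24) and (25) yield
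$$\lim\big(\langle H_N\rangle_{\Psi_N}-Ne_{\rm GP}\big)=q_u(\Phi)+\tfrac12(\|V\|_1-g)\|\xi-\xi_\Phi\|^2.$$
This is less than $E$ when $\xi$ is close to $\xi_\Phi$. ∎

## 8. Proof of Theorem 1

Write $\Delta(\Psi)=\langle H_N\rangle_\Psi-E_N\ge0$. Proposition 10 gives $E_N\le Ne_{\rm GP}+C$. So if $\Delta(\Psi_N)$ is bounded, Lemma 5 and Markov's inequality give
$$\mathbb E\,\Delta(\Psi_{N,b})\le\Delta(\Psi_N)+C\varepsilon,\qquad\mathbb P\big(s(\Psi_{N,b})>\varepsilon^{-2}\big)\le C\varepsilon.\tag{26}$$
In particular, if $\Delta(\Psi_N)\to0$, then the event
$$\Delta(\Psi_{N,b})\le\sqrt\varepsilon,\qquad s(\Psi_{N,b})\le\varepsilon^{-2}\tag{27}$$
has probability at least $1-C\sqrt\varepsilon-o(1)$.

Apply this to ground states, with a fixed small $\varepsilon$. Then (15) gives $E_N\ge Ne_{\rm GP}-C$. By Proposition 10, $e_{\rm B}\ge-C$ on $\mathcal M$.

**(b)** Let $\gamma_{\Psi_N}\to P_u$. We may pass to a subsequence realizing the liminf, and assume that it is a finite number $E$.

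By Lemma 5, $\mathbb E(1-\langle u,\gamma_{\Psi_{N,b}}u\rangle)\to0$. So for some $\delta_N\to0$, the conditions $\|\gamma_{\Psi_{N,b}}-P_u\|_1\le\delta_N$ and $s(\Psi_{N,b})\le\varepsilon^{-2}$ hold together with probability at least $1-C\varepsilon-o(1)$. By (26), some such $b$ satisfies $\Delta(\Psi_{N,b})\le\Delta(\Psi_N)+C'\varepsilon$. Proposition 9 gives $e_{\rm B}(u)\le E+C'\varepsilon$, and we let $\varepsilon\to0$.

Proposition 10 and a diagonal argument give a sequence attaining $e_{\rm B}(u)$. If $u_j\to u$ in $\mathcal M$, a second diagonal argument gives $e_{\rm B}(u)\le\liminf e_{\rm B}(u_j)$. Thus $e_{\rm B}$ is lower semicontinuous.

**(a)** The upper bound is Proposition 10. For the lower bound, take a subsequence realizing $\liminf(E_N-Ne_{\rm GP})$ and apply Proposition 9 to states satisfying (27). This gives
$$\liminf(E_N-Ne_{\rm GP})+\sqrt\varepsilon\ge\min_{\mathcal M}e_{\rm B}.$$

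**(c)** Let $\mathcal C_\varepsilon=\{P_u:u\in\mathcal M,\ e_{\rm B}(u)\le\min e_{\rm B}+\sqrt\varepsilon\}$. On the event (27), the distance from $\gamma_{\Psi_{N,b}}$ to $\mathcal C_\varepsilon$ tends to zero uniformly in $b$. Otherwise some sequence would contradict (a) and Proposition 9.

Average over $b$ and use the last estimate of Lemma 5. Then $\gamma_{\Psi_N}$ is within $C\sqrt\varepsilon+o(1)$ of the convex hull of $\mathcal C_\varepsilon$. As $\varepsilon\to0$, the compact sets $\mathcal C_\varepsilon$ decrease to $\{P_u:u\in\mathcal M_*\}$, which proves the claim.

**(d)** Take $u_1,\dots,u_j\in\mathcal M_*$ with distinct projections, and let $\Psi_N^i$ be the sequences attaining (b). By (a), $(H_N-E_N)^{1/2}\Psi_N^i\to0$.

The two-particle density matrix of $\Psi_N^l$ tends to $P_{u_l}\otimes P_{u_l}$. Hence
$$\big(N^{-1}d\Gamma(P_{u_i})-|\langle u_i,u_l\rangle|^2\big)\Psi_N^l\to0.$$
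For $i\ne l$, the vectors $\Psi_N^i$ and $\Psi_N^l$ are thus approximate eigenvectors of one self-adjoint operator with different eigenvalues. So the $\Psi_N^i$ are asymptotically orthonormal, and the min–max principle finishes the proof. ∎

## 9. Proof of Theorem 2

Call the mean-field Hamiltonian $H$. The assumption gives $|V|\le\delta(h_1+h_2)+C_\delta$ for every $\delta>0$. After adding a constant to $h$, we may assume $H\ge\frac12d\Gamma(h)$. Product states give $\inf{\rm spec}\,H\le Ne_{\rm H}$. Put $C_0=2e_{\rm H}+2$, and let $\Lambda\ge16C_0$.

Lemma 5 holds for $H$, and only its energy estimate needs comment. The group $e^{i\tau B_j}$ is uniformly bounded on the form domain of $h$ and has a bounded generator there. So the average of the conjugates of $V$ at $\pm\tau$ is at most $V+C\tau^2(h_1+h_2)$, which suffices.

By Markov's inequality, there is then a normalized $\Psi$ with $\langle H\rangle_\Psi\le\inf{\rm spec}\,H+C_\Lambda$ and $s(\Psi)\le C_\Lambda$. For large $N$, Lemma 6 applies unchanged. We expand around $u=v$, and put $n=n_v$.

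Since $\gamma_\Psi$ commutes with $P_u$,
$$\langle d\Gamma(h)\rangle_\Psi=(N-n)\langle u,hu\rangle+\|h^{1/2}a\Phi\|^2.$$
By (8), the interaction energy is
$$\frac1{2(N-1)}\iint V(x-y)\big\|Nu(x)u(y)\beta\Phi+Y_0\big\|^2,\qquad Y_0=a_xa_y\Phi+\sqrt NJ.$$
We estimate its three parts. The constants are independent of $\Lambda$, because $\langle u,hu\rangle\le2C_0$.

- The part without $Y_0$ is $\frac N2\langle u\otimes u,V\,u\otimes u\rangle+O(n+1)$.
- The cross term is $O(n+1)$. This follows from $\|V\,u\otimes u\|\le C$ and (10), in which $\langle u,\gamma_\Psi Q\psi\rangle=0$.
- We have $\|Y_0\|^2\le CNn$ and $\|h_1^{1/2}Y_0\|^2\le CN(\|h^{1/2}a\Phi\|^2+n)$. Taking $\delta$ small, the part quadratic in $Y_0$ is at least $-\frac12\|h^{1/2}a\Phi\|^2-Cn$.

Thus
$$\langle H\rangle_\Psi\ge Ne_{\rm H}+\tfrac12\|h^{1/2}a\Phi\|^2-C_3(n+1),$$
with $C_3$ independent of $\Lambda$. By (12), $n\le C_\Lambda+8\Lambda^{-1}\|h^{1/2}a\Phi\|^2$. Choosing $\Lambda=16\max(C_0,C_3)$ proves the theorem for large $N$. The finitely many remaining $N$ are absorbed into $C'$. ∎
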